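\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
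\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Boolean powers and W$^*$-superrigidity]{Boolean powers\\ and W$^*$-superrigidity of group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group of locally constant maps from the Cantor set to a nonabelian free group is completely determined by its von Neumann algebra. Thus there are residually free W$^*$-superrigid groups, even though the free group factors are all isomorphic. More generally, the free group can be replaced by any countable nonamenable group whose nontrivial elements have amenable centralizers and which satisfies the descending chain condition on centralizers. No negative curvature, approximation property or property (T) is assumed. In particular, we also obtain W$^*$-superrigid groups of finite exponent.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of von Neumann algebras asks how much of a countable group $G$ is remembered by its von Neumann algebra $L(G)$. One says that $G$ is \emph{W$^*$-superrigid} when nothing is lost. This means that for every countable group $\Lambda$ and every isomorphism $\theta : L(\Lambda) \to L(G)$, there are a group isomorphism $\delta : \Lambda \to G$, a character $\chi : \Lambda \to \T$ and a unitary $w \in L(G)$ such that
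$$\theta(v_h)=\chi(h)\, w u_{\delta(h)} w^* \quad \text{for all } h \in \Lambda.$$
Here $(u_g)_{g \in G}$ and $(v_h)_{h \in \Lambda}$ denote the canonical unitaries.

Many groups are very far from having this property. By Connes' theorem \cite{Co75}, all amenable ICC groups give the same factor. The free group factors $L(\F_n)$, $n \geq 2$, were recently shown to be mutually isomorphic \cite{OA26}. For a direct product of free groups, the von Neumann algebra therefore remembers the product structure \cite{OP03,CdSS15} but not the individual factors. The first W$^*$-superrigid groups were found by Ioana, Popa and Vaes \cite{IPV10} among generalized wreath products. Later examples include left-right wreath products \cite{BV12,DV24}, amalgamated free products \cite{CI17} and wreath-like products with property (T) \cite{CIOS21}. In these works, the group is recovered from a Bernoulli-type structure, with the help of property (T) or of some form of negative curvature.

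This leaves open whether superrigidity can occur close to the free groups themselves: \emph{can a residually free group be W$^*$-superrigid?} One can also ask whether it can follow from an elementary condition on a group, with no geometry behind it. We know of no earlier result of either kind, and in this paper we answer both questions positively.

Let $X$ be the Cantor set. The \emph{Boolean power} of a countable group $\Gamma$ is the countable group $\Gamma[X]$ of all locally constant maps $X \to \Gamma$, with pointwise multiplication. Equivalently, it is the direct limit of the diagonal embeddings
$$\Gamma \subset \Gamma^2 \subset \Gamma^4 \subset \Gamma^8 \subset \cdots.$$
Every clopen set $U \subset X$ gives a tensor product decomposition $M=M_U \ovt M_{U^c}$ of $M=L(\Gamma[X])$. We study $M$ by means of the following two tools.

\subsubsection*{Rigidity near a point.} Every element of $\Gamma[X]$ is constant near a given point $z \in X$. Hence the conditional expectations onto the algebras of maps that are constant on smaller and smaller neighborhoods of $z$ converge to the identity. This is a deformation of $M$ which exists for every $\Gamma$. When the centralizers of $\Gamma$ are amenable, Popa's spectral gap argument \cite{Po06} applies to it. We use it to locate the algebras $\Delta(M_U)$, where $\Delta$ is the comultiplication \cite{PV09,IPV10} of an arbitrary group $\Lambda$ with $L(\Lambda)=M$.

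\subsubsection*{Partial flips.} Let $\sigma_U$ be the automorphism of $M \ovt M$ which exchanges the two copies of $M_U$ and nothing else. Such automorphisms were used by Isono and Marrakchi \cite{IM19} to study tensor factors. We show that all the $\sigma_U$ preserve $\Delta$ up to unitary conjugacy, and we then choose $U$ so that $U$ and $U^c$ are both almost dense in $X$. A given locally constant map can now be read either on $U$, which is flipped, or on $U^c$, which is not. Comparing the two readings shows that every $v_h$ has a large Fourier coefficient with respect to $\Gamma[X]$.

\bigskip

We turn to the precise statements. By a \emph{centralizer} of $\Gamma$ we mean a subgroup of the form $C_\Gamma(S)$ with $S \subset \Gamma$. Let $\cC$ be the class of all countable nonamenable groups $\Gamma$ such that
\begin{itemize}
\item $C_\Gamma(\gamma)$ is amenable for every $\gamma \neq e$, and
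\item $\Gamma$ has no infinite strictly decreasing sequence of centralizers.
\end{itemize}

\begin{letterthm} \label{main}
For every $\Gamma \in \cC$, the Boolean power $\Gamma[X]$ is W$^*$-superrigid.
\end{letterthm}

The class $\cC$ contains the nonabelian free groups and, more generally, all torsion-free nonelementary hyperbolic groups. It also contains groups of a very different nature, such as the torsion-free finite index subgroups of $\mathrm{SL}(3,\Z)$ and the free Burnside groups of large odd exponent (Example \ref{examples}).

It is essential that $X$ has no isolated point. Such a point would split off $\F_2$ as a direct factor of $\F_2[X]$, and one could replace this factor by $A * \Z$, with $A$ a countably infinite abelian torsion group, without changing the von Neumann algebra. Note also that the groups $\Gamma[X]$ are not finitely generated.

The evaluation maps $\Gamma[X] \to \Gamma$ separate the elements of $\Gamma[X]$. So Theorem \ref{main} has the following immediate consequence.

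\begin{lettercor} \label{cor examples}
The following holds:
\begin{itemize}
\item[$(\rm i)$] For $2 \leq n \leq \infty$, the group $\F_n[X]$ is residually free and W$^*$-superrigid.
\item[$(\rm ii)$] For every odd $n \geq 665$, there is an infinite W$^*$-superrigid group of exponent $n$.
\end{itemize}
\end{lettercor}

The group $\F_n[X]$ is an increasing union of finite products of free groups. It therefore has the Haagerup property and is weakly amenable with constant $1$. Every term of this union has a von Neumann algebra that does not depend on $n$. Our last result shows that the limit nevertheless remembers $n$.

\begin{lettercor} \label{cor invariants}
Let $\Gamma,\Gamma' \in \cC$. Then the following holds:
\begin{itemize}
\item[$(\rm i)$] $L(\Gamma[X]) \cong L(\Gamma'[X])$ if and only if $\Gamma \cong \Gamma'$.
\item[$(\rm ii)$] The fundamental group of $L(\Gamma[X])$ is trivial.
\end{itemize}
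\end{lettercor}

\tableofcontents

\section{Preliminaries}

In this section, $G$ is any countable group and $M=L(G)$, with its trace $\tau$. All subalgebras are unital von Neumann subalgebras. We call $P \subset M$ \emph{semiregular} if its normalizer has trivial relative commutant in $M$. For a subgroup $H<G$, we denote by $E_H$ the trace preserving conditional expectation onto $L(H)$. We write $\langle M,Q\rangle$ for the basic construction of $Q \subset M$ and we put $\langle M,H\rangle=\langle M,L(H)\rangle$. This is the commutant in $\B(\ell^2(G))$ of the right translations by $H$.

\subsection*{Intertwining}
For $\Omega \subset G$, let $p_\Omega$ be the orthogonal projection onto $\ell^2(\Omega)$. We say that $\Omega$ is \emph{$H$-small} if it is a finite union of sets $aHb$ with $a,b \in G$. Following Popa, we write $P \prec Q$ if $P' \cap \langle M,Q\rangle$ contains a nonzero projection of finite trace. We abbreviate $P \prec L(H)$ to $P \prec H$.

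\begin{thm}[{\cite[Section 2]{Po03}, see also \cite[Lemma 2.4]{Va10}}] \label{popa}
Let $\cG \subset \cU(M)$ be a subgroup and let $\mathcal{F}$ be a countable family of subgroups of $G$. The following are equivalent:
\begin{itemize}
\item $\cG'' \nprec H$ for all $H \in \mathcal{F}$.
\item There is a sequence $x_n \in \cG$ with $\|E_H(ax_nb)\|_2 \to 0$ for all $a,b \in M$ and all $H \in \mathcal{F}$.
\item There is a sequence $x_n \in \cG$ with $\|p_\Omega x_n\|_2 \to 0$ for all $H \in \mathcal{F}$ and all $H$-small sets $\Omega$.
\end{itemize}
\end{thm}

The equivalence of the first two conditions holds for arbitrary subalgebras in place of the $L(H)$. Recall also that $M \prec H$ if and only if $H$ has finite index in $G$.

\subsection*{Relative amenability}
For a functional $\varphi$ on $\langle M,Q\rangle$ and $x \in M$, put $[x,\varphi](T)=\varphi(Tx-xT)$. If $\varphi$ is positive and $\varphi|_M \leq \tau$, the Cauchy--Schwarz inequality gives
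\begin{equation} \label{CS}
\|[x,\varphi]\| \leq 2\|x\|_2 .
\end{equation}
In that case, $\{x \in M \mid [x,\varphi]=0\}$ is a von Neumann algebra. We say that $\varphi$ is \emph{$P$-central} if $[x,\varphi]=0$ for all $x \in P$. We write $P \lessdot Q$ if $P$ is \emph{amenable relative to} $Q$ in the sense of \cite{OP07}, that is, if $\tau$ extends to a $P$-central state on $\langle M,Q\rangle$. This relation is preserved when we enlarge the ambient tracial algebra, and when we tensor $P$, $Q$ and $M$ by the same tracial algebra. Again, $P \lessdot H$ stands for $P \lessdot L(H)$.

\begin{prop} \label{facts}
Let $P,Q,R \subset M$ be subalgebras and let $H,K$ be normal subgroups of $G$.
\begin{itemize}
\item[$(\rm i)$] If $P \lessdot Q$ and $Q \lessdot R$, then $P \lessdot R$ \cite[Proposition 2.4]{OP07}.
\item[$(\rm ii)$] Let $P$ be semiregular. If $\langle M,Q\rangle$ has a nonzero $P$-central positive functional which is normal on $M$, then $P \lessdot Q$. In particular, $P \prec Q$ implies $P \lessdot Q$ \cite[Lemma 2.6]{DHI16}.
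\item[$(\rm iii)$] If $P \lessdot H$ and $P \lessdot K$, then $P \lessdot H \cap K$ \cite[Proposition 2.7]{PV11}.
\item[$(\rm iv)$] Let $P$ be semiregular. If $P \prec H$ and $P \prec K$, then $P \prec H \cap K$ \cite[Lemmas 2.4 and 2.8]{DHI16}.
\end{itemize}
\end{prop}

The next lemma will let us move almost central states from one normal subgroup to a nearby one.

\begin{lem} \label{transport}
Let $H,K,K'$ be subgroups of $G$ such that $K$ is normal and $H \cap K \subset K'$. For every state $\varphi$ on $\langle M,K\rangle$ extending $\tau$, there is a state $\psi$ on $\langle M,K'\rangle$ extending $\tau$ such that
$$\|[x,\psi]\| \leq \|[x,\varphi]\|+4\|x-E_H(x)\|_2 \quad \text{for all } x \in M.$$
\end{lem}
\begin{proof}
For $T \in \langle M,K'\rangle$, the operator $S=p_HTp_H$ on $\ell^2(H)$ commutes with the right translations by $H \cap K$. Hence $S \otimes 1$ is a well defined operator on
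$$\ell^2(H) \otimes_{L(H \cap K)} \ell^2(K)=\ell^2(HK),$$
and it commutes with the right translations by $K$. Now $\ell^2(G)$ is a direct sum of right translates of $\ell^2(HK)$. Let $\Psi(T)$ be the direct sum of the corresponding conjugates of $S \otimes 1$. Since $K$ is normal, $\Psi(T) \in \langle M,K\rangle$. The map $\Psi$ is unital, completely positive and equal to $E_H$ on $M$, so it is $L(H)$-bimodular. Put $\psi=\varphi \circ \Psi$. Then $\|[E_H(x),\psi]\| \leq \|[E_H(x),\varphi]\|$, and we conclude by using \eqref{CS} twice.
\end{proof}

\subsection*{Height}
The \emph{height} of $x \in L(G)$ is $\mathrm{ht}(x)=\max_{g \in G}|\tau(xu_g^*)|$.

\begin{thm}[{\cite[Theorem 3.1]{IPV10}}] \label{height}
Suppose that $G$ is ICC and that $L(G)=L(\Lambda)$. If $\inf_{h \in \Lambda}\mathrm{ht}(v_h)>0$, then there is a unitary $w \in L(G)$ with $\T\Lambda=w(\T G)w^*$.
\end{thm}

\subsection*{The class $\cC$}
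Let $\Gamma \in \cC$. Then $\Gamma$ is ICC, so both $\Gamma$ and $\{e\}$ are centralizers. Intersections and conjugates of centralizers are centralizers. By the chain condition, every centralizer is the centralizer of a finite set, so there are only countably many of them. The chain condition also shows that no centralizer is conjugate to a proper subgroup of itself.

\begin{example} \label{examples}
Suppose that all nontrivial elements of $\Gamma$ have abelian centralizers. Two such centralizers are then equal or intersect trivially, so $\Gamma \in \cC$ as soon as $\Gamma$ is countable and nonamenable. This covers the nonabelian free groups and the torsion-free nonelementary hyperbolic groups. By \cite{Ad79,Ad82}, it also covers the free Burnside groups $B(m,n)$ with $m \geq 2$ and $n \geq 665$ odd.

Linear groups always satisfy the chain condition. An element of $\mathrm{SL}(3,\Z)$ with a nonsolvable centralizer is diagonalizable with a repeated eigenvalue, so its eigenvalues are $\pm 1$. Hence every torsion-free nonamenable subgroup of $\mathrm{SL}(3,\Z)$ belongs to $\cC$.
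\end{example}

\section{Rigidity for large subalgebras}

In this section, we fix $\Gamma \in \cC$ and a Cantor set $Y$, and we put $G=\Gamma[Y]$ and $M=L(G)$. The group $G$ is ICC because $\Gamma$ is. We show that sufficiently large subalgebras of $M$ have spectral gap, and we locate their commuting generating pairs.

For $C \subset Y$, let $K_C$ be the normal subgroup of all $g \in G$ that are trivial on $C$. We write $K_z=K_{\{z\}}$, so that $G/K_z=\Gamma$. For a nonempty clopen set $V \subset Y$ and a subgroup $A<\Gamma$, put
$$A_V=\{ g \in G \mid g|_V \text{ is constant with value in } A\} \cong K_V \times A .$$
In particular, $\{e\}_V=K_V$. As $V$ shrinks to a point, we have $\|x-E_{\Gamma_V}(x)\|_2 \to 0$ for every $x \in M$.

\begin{df}
A subalgebra $N \subset M$ is \emph{large} if the following conditions hold:
\begin{itemize}
\item[$(\rm L1)$] $N' \cap M=\C$.
\item[$(\rm L2)$] There is no $z \in Y$ with $N \lessdot K_z$.
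\item[$(\rm L3)$] Every $z \in Y$ has a clopen neighborhood $V$ such that $N \nprec H$ for every subgroup $H \supset K_V$ of infinite index in $G$.
\end{itemize}
\end{df}
If $V$ is as in $(\rm L3)$, then so is every nonempty clopen subset of $V$.

Fix a free ultrafilter $\omega$ on $\mathbf{N}$ and consider the $M$-$M$-bimodule $\cH=\rL^2(M^\omega)$. If $\Omega$ is a coset of a subgroup of $G$, then $p_\Omega$ maps $M$ into $M$ and is bounded for the operator norm. The same is therefore true when $\Omega$ is a Boolean combination of cosets. For all such $\Omega$, we obtain mutually commuting projections on $\cH$, still denoted by $p_\Omega$. For $H<G$, we put
$$e_H=\sup\{p_\Omega \mid \Omega \text{ is $H$-small}\} \in \B(\cH).$$
The projection $e_H$ commutes with all the $p_\Omega$ and with the left and right actions of $M$. The range of $e_{\{e\}}$ is $\rL^2(M)$. We call a vector $\xi \in \cH$ \emph{tracial} if $\langle x\xi,\xi\rangle=\langle \xi x,\xi\rangle=\tau(x)$ for all $x \in M$.

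Our first lemma is a spectral gap argument in the sense of \cite{Po06}. This is where we use the amenability of centralizers.

\begin{lem} \label{constant}
Let $Q \subset M$ be semiregular and let $z \in Y$ be such that $Q \not\lessdot K_z$. If $V$ is a small enough clopen neighborhood of $z$, then $\|p_{\Gamma_V}\xi\|^2 \geq \frac12$ for every $Q$-central tracial vector $\xi \in \cH$.
\end{lem}
\begin{proof}
Fix a clopen neighborhood $V$ of $z$ and put $H=\Gamma_V$. We first construct a unital completely positive map
$$\Phi : \langle M,K_z\rangle \to \B(\ell^2(G \setminus H))$$
which sends $x \in M$ to the left multiplication by $E_H(x)$ and whose range commutes with the right action of $L(H)$.

Every double coset of $H$ in $G \setminus H$ has a representative $l \neq e$ which is supported in $V$ and satisfies $l(z)=e$. The group $A=C_\Gamma(l(V))$ is amenable. We have $H \cap lHl^{-1}=A_V$, and $l$ commutes with $A_V$. Hence
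$$\ell^2(HlH) \cong \ell^2(H) \otimes_{L(A_V)} \ell^2(H)$$
as $L(H)$-bimodules. For $T \in \langle M,K_z\rangle$, the operator $p_HTp_H$ on $\ell^2(H)$ commutes with the right translations by $H \cap K_z=K_V$. Average its conjugates under the right translations by $A$ with respect to an invariant mean. This gives an operator $S$ which commutes with the right translations by $A_V$. We let $\Phi(T)$ act on $\ell^2(HlH)$ as $S \otimes 1$.

Suppose now that the conclusion fails for $V$ and some $\xi$. Then $\eta=(1-p_H)\xi$ satisfies $\|\eta\|^2>\frac12$. Represent $\eta$ by a bounded sequence $\eta_n \in \ell^2(G \setminus H)$ and put
$$\varphi_V(T)=\lim_{n \to \omega}\langle \Phi(T)\eta_n,\eta_n\rangle, \quad T \in \langle M,K_z\rangle.$$
Since $p_H$ is $L(H)$-bimodular and $\xi$ is tracial, we have $\varphi_V|_M \leq \tau$. Let $x \in Q$, $y=E_H(x)$ and $\varepsilon=\|x-y\|_2$. Then
$$\|y\eta-\eta y\| \leq \|y\xi-\xi y\| \leq 2\varepsilon,$$
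and the same holds for $y^*$. The range of $\Phi$ commutes with the right action of $y$, so $\|[y,\varphi_V]\| \leq 4\varepsilon$. By \eqref{CS}, we get
$$\|[x,\varphi_V]\| \leq 6\|x-E_{\Gamma_V}(x)\|_2 \quad \text{for all } x \in Q.$$
If this happens for arbitrarily small $V$, a weak$^*$ limit point of the $\varphi_V$ is a $Q$-central positive functional $\varphi$ with $\varphi(1) \geq \frac12$ and $\varphi|_M \leq \tau$. By Proposition \ref{facts}.(ii), this gives $Q \lessdot K_z$, a contradiction.
\end{proof}

The second lemma is a relative mixing argument of the kind introduced in \cite[Section 3]{Po03}. Together with the chain condition, it will allow us to pass from $\Gamma_V$ down to $K_V$.

\begin{lem} \label{mixing}
Let $\cG \subset \cU(M)$ be a subgroup such that $\cG''$ is large, and let $V$ be as in $(\rm L3)$. Let $A \neq \{e\}$ be a centralizer of $\Gamma$. Let $\xi \in e_{A_V}\cH$ be such that $e_{B_V}\xi=0$ for every centralizer $B \subsetneq A$. Then there is a sequence $x_n \in \cG$ such that $\|p_\Omega(x_n\xi x_n^*)\| \to 0$ for every $A_V$-small set $\Omega$.
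\end{lem}
\begin{proof}
Put $H=A_V$, let $H'$ be the normalizer of $H$ in $G$, and fix $z \in V$. For every $g \in G$, we have $H \cap g^{-1}Hg=B_V$, where $B$ is the centralizer
$$B=A \cap g(z)^{-1}Ag(z) \cap C_\Gamma\big(g(z)^{-1}g(V)\big).$$
Since $A$ is not conjugate to a proper subgroup of itself, we have $B=A$ if and only if $g \in H'$.

It follows that $H'$ has infinite index. Indeed, take $\gamma \in \Gamma$ which does not commute with $A$, and take pairwise disjoint nonempty clopen sets $W_i \subset V \setminus \{z\}$, $i \in \mathbf{N}$. Let $g_i$ be equal to $\gamma$ on $W_i$ and to $e$ elsewhere. Then $g_i^{-1}g_j \notin H'$ for $i \neq j$. By $(\rm L3)$ and Theorem \ref{popa}, there is a sequence $x_n \in \cG$ with $\|E_{H'}(ax_nb)\|_2 \to 0$ for all $a,b \in M$.

Let $\cH_0$ be the space of all $\eta \in p_H\cH$ such that $e_{B_V}\eta=0$ for every centralizer $B \subsetneq A$. If $g \notin H'$ and $k \in G$, the set $H \cap g^{-1}Hk^{-1}$ is empty or a coset of $H \cap g^{-1}Hg$. Hence $p_H(u_g\eta u_k)=0$ for $\eta \in \cH_0$. By linearity and normality, we get
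$$p_H(x\eta y)=p_H(E_{H'}(x)\eta y) \quad \text{for all } x,y \in M,\ \eta \in \cH_0 .$$
For all $a,b,c,d \in G$ and $\eta \in \cH_0$, we deduce that
$$\|p_{cHd}(x_nu_a\eta u_bx_n^*)\| \leq \|E_{H'}(u_c^*x_nu_a)\eta\| \to 0.$$
By assumption, $\xi$ lies in the closed linear span of the vectors $u_a\eta u_b$ with $a,b \in G$ and $\eta \in \cH_0$. The lemma follows.
\end{proof}

\begin{thm} \label{gap}
If $N \subset M$ is large, then $N' \cap M^\omega=\C$.
\end{thm}
\begin{proof}
Let $z \in Y$. Choose a clopen neighborhood $V$ of $z$ as in $(\rm L3)$ and as in Lemma \ref{constant} for $Q=N$. We claim that $e_{K_V}$ fixes every $N$-central vector of $\cH$.

Otherwise, there is an $N$-central unit vector $\xi$ with $e_{K_V}\xi=0$. It is tracial by $(\rm L1)$, so $e_{\Gamma_V}\xi \neq 0$ by Lemma \ref{constant}. Let $A$ be a minimal centralizer such that $\zeta=e_{A_V}\xi \neq 0$. Then $A \neq \{e\}$, and Lemma \ref{mixing} applies to $\zeta$ and $\cG=\cU(N)$. Since $\zeta$ is $N$-central, it gives $p_\Omega\zeta=0$ for every $A_V$-small set $\Omega$. So $\zeta=0$, and this contradiction proves the claim.

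Now cover $Y$ by finitely many such sets $V_1,\dots,V_m$. If $\Omega_i$ is $K_{V_i}$-small for every $i$, then $\Omega_1 \cap \dots \cap \Omega_m$ is finite. Hence every $N$-central vector is fixed by $e_{\{e\}}$, that is, it lies in $\rL^2(M)$. We conclude by $(\rm L1)$.
\end{proof}

\begin{thm} \label{commuting}
Let $P,Q \subset M$ be commuting subalgebras which generate a large subalgebra $N$. Then the set $W=\{z \in Y \mid Q \not\lessdot K_z\}$ is clopen, and we have
$$P \prec K_W \quad \text{and} \quad Q \lessdot K_{W^c}.$$
\end{thm}
\begin{proof}
The group $\cG=\cU(P)\,\cU(Q)$ generates $N$ and normalizes $P$ and $Q$. So both algebras are semiregular.

\emph{Step 1. Every $z \in W$ has a clopen neighborhood $V$ such that $P \prec K_V$.}

Take $V$ as in $(\rm L3)$ and as in Lemma \ref{constant}. The unitaries of $P$ are $Q$-central tracial vectors, so $P \prec \Gamma_V$ by Theorem \ref{popa}. Let $A$ be a minimal centralizer such that $P \prec A_V$, and suppose that $A \neq \{e\}$. By Theorem \ref{popa}, there are $\varepsilon>0$ and an $A_V$-small set $\Omega$ such that $\|p_\Omega u\|_2 \geq \varepsilon$ for all $u \in \cU(P)$, hence for all $u \in \cU(P^\omega)$. The same theorem provides $u \in \cU(P^\omega)$ with $e_{B_V}u=0$ for every centralizer $B \subsetneq A$. The vector $\xi=e_{A_V}u$ then satisfies
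$$\|p_\Omega(x\xi x^*)\|=\|p_\Omega(xux^*)\| \geq \varepsilon \quad \text{for all } x \in \cG,$$
which contradicts Lemma \ref{mixing}.

\emph{Step 2. If $y_n \to z$ and $P \prec K_{y_n}$ for all $n$, then $z \in W$.}

We first check that the canonical trace of $\langle M,K_{y_n}\rangle$ is semifinite on the relative commutant $D_n=P' \cap \langle M,K_{y_n}\rangle$. Let $q \neq 0$ be the supremum of all projections of finite trace in $D_n$. Since $K_{y_n}$ is normal, conjugation by the right translations of $G$ preserves $D_n$ and the trace. Thus $q \in M$. Likewise, $q$ commutes with the normalizer of $P$, so $q=1$.

Let $F_n : \langle M,K_{y_n}\rangle \to D_n$ be the trace preserving normal conditional expectation. It is $Q$-bimodular, and $F_n \circ \Ad(u)=F_n$ for all $u \in \cU(P)$. For $x \in M$, the trace preserving expectation of $x$ onto $P' \cap M$ lies in the weakly closed convex hull of $\{uxu^* \mid u \in \cU(P)\}$, so it is equal to $F_n(x)$.

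Suppose that $Q \lessdot K_z$. Choose clopen sets $V_n \supset \{z,y_n\}$ which shrink to $z$, and observe that
$$\Gamma_{V_n} \cap K_z=K_{V_n}=\Gamma_{V_n} \cap K_{y_n}.$$
Lemma \ref{transport} with $H=\Gamma_{V_n}$ gives states $\varphi_n$ on $\langle M,K_{y_n}\rangle$ which extend $\tau$ and satisfy $\|[x,\varphi_n]\| \to 0$ for all $x \in Q$. The states $\varphi_n \circ F_n$ have the same two properties, and they are also $P$-central. Applying Lemma \ref{transport} in the other direction, we get states $\psi_n$ on $\langle M,K_z\rangle$ which extend $\tau$ and satisfy $\|[x,\psi_n]\| \to 0$ for all $x \in P \cup Q$. Any weak$^*$ limit point of $(\psi_n)_n$ is $N$-central. This contradicts $(\rm L2)$.

\emph{Step 3. End of the proof.}

Steps 1 and 2 show that $W=\{z \in Y \mid P \prec K_z\}$, and that this set is both open and closed. Covering $W$ by finitely many sets $V$ as in Step 1, we get $P \prec K_W$ from Proposition \ref{facts}.(iv).

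Finally, take a finite partition of $W^c$ into nonempty clopen sets. Let $F$ consist of one point from each piece, and let $H$ be the group of all $g \in G$ that are constant on each piece. Then $Q \lessdot K_F$ by Proposition \ref{facts}.(iii), and $H \cap K_F=K_{W^c}$. Lemma \ref{transport} gives a state $\psi$ on $\langle M,K_{W^c}\rangle$ which extends $\tau$ and satisfies $\|[x,\psi]\| \leq 4\|x-E_H(x)\|_2$ for all $x \in Q$. Letting the mesh of the partition tend to $0$, we obtain $Q \lessdot K_{W^c}$.
\end{proof}

\section{The comultiplication and partial flips}

From now on, we fix $\Gamma \in \cC$ and put $G=\Gamma[X]$. We assume that $M=L(G)=L(\Lambda)$ for some countable group $\Lambda$, which is necessarily ICC. In this section, we prove that the comultiplication
$$\Delta : M \to M \ovt M, \quad \Delta(v_h)=v_h \otimes v_h,$$
is invariant under all partial flips, up to unitary conjugacy.

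For a clopen set $U \subset X$, put $G_U=K_{U^c}$ and $M_U=L(G_U)$. We will apply the previous section to $M \ovt M$ and $M \ovt M \ovt M$. Indeed, $G^n=\Gamma[Y]$, where $Y$ is the disjoint union of $n$ copies of $X$.

For a continuous map $r : X \to X$, define trace preserving embeddings $\beta^1_r,\beta^2_r$ of $M \ovt M$ into $M \ovt M \ovt M$ by
$$\beta^1_r(u_g \otimes u_k)=u_g \otimes u_k \otimes u_{g \circ r}, \qquad \beta^2_r(u_g \otimes u_k)=u_g \otimes u_k \otimes u_{k \circ r}.$$
Put $\pi_i=\beta^i_{\id} \circ \Delta$ for $i=1,2$. If $v_h=\sum_g f(g)u_g$, then
\begin{equation} \label{pi}
\pi_1(v_h)=\sum_{g \in G} f(g)\, u_g \otimes v_h \otimes u_g, \qquad \pi_2(v_h)=\sum_{k \in G} f(k)\, v_h \otimes u_k \otimes u_k .
\end{equation}

\begin{lem} \label{large}
The subalgebras $\Delta(M) \subset M \ovt M$ and $\pi_1(M) \subset M \ovt M \ovt M$ are large.
\end{lem}
\begin{proof}
$(\rm L1)$ Take $x$ in either relative commutant and expand it along the basis $(v_h)_{h \in \Lambda}$ of the second leg. The $2$-norms of the coefficients are constant on the conjugacy classes of $\Lambda$, so only the coefficient of $v_e$ can be nonzero. For $\Delta$, it follows that $x \in \mathcal{Z}(M) \otimes 1=\C$. For $\pi_1$, it follows that $x$ commutes with $\beta^1_{\id}(M \otimes 1)$, hence with all $u_g \otimes 1 \otimes u_g$. Since $G$ is ICC, $x$ is a scalar.

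$(\rm L2)$ Let $A_1,A_2$ be von Neumann algebras containing $M$. Let $\varphi$ be a $\Delta(M)$-central state on $A_1 \ovt A_2$ which extends the trace of $M \ovt M$. Its restriction to each $A_i$ is invariant under all $\Ad(v_h)$, so it is $M$-central. The same holds for the comultiplication $u_g \mapsto u_g \otimes u_g$ of $G$. Suppose that $(\rm L2)$ fails. We apply this observation once in the case of $\Delta$. In the case of $\pi_1$, we first separate the second leg from the other two, and then the first leg from the third. In both cases, we get an $M$-central state on $\langle M,K_z\rangle$ for some $z \in X$. Its restriction to $\ell^\infty(G/K_z)$ is an invariant mean on $\Gamma$, which is impossible.

$(\rm L3)$ Take for $V$ the $i$-th copy of $X$. A subgroup of infinite index containing $K_V$ is the preimage, under the $i$-th coordinate map, of a subgroup $H<G$ of infinite index. By Theorem \ref{popa}, there are $h_n \in \Lambda$ with $\|p_\Omega v_{h_n}\|_2 \to 0$ for every $H$-small set $\Omega$. The part of $\Delta(v_h)$, or of $\pi_1(v_h)$, whose $i$-th coordinate lies in $\Omega$ has $2$-norm $\|p_\Omega v_h\|_2$. So Theorem \ref{popa} gives $(\rm L3)$.
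\end{proof}

The next proposition is a product rigidity statement, analogous to those proved for products of hyperbolic groups in \cite{CdSS15,DHI16}.

\begin{prop} \label{support}
For every clopen set $U \subset X$, we have $\Delta(M_U) \prec M_U \ovt M_U$.
\end{prop}
\begin{proof}
Apply Theorem \ref{commuting} to $Q=\Delta(M_U)$ and $P=\Delta(M_{U^c})$. Since $\Delta$ is invariant under the flip of $M \ovt M$, the resulting subset of $X \sqcup X$ consists of two copies of the same clopen set $s(U) \subset X$. We get
\begin{equation} \label{located}
\Delta(M_U) \lessdot M_{s(U)} \ovt M_{s(U)} \quad \text{and} \quad \Delta(M_{U^c}) \prec M_{s(U)^c} \ovt M_{s(U)^c}.
\end{equation}
By its definition and by \eqref{located}, $s(U)$ is the smallest clopen set $W$ such that $\Delta(M_U) \lessdot M \ovt M_W$. In particular, $s$ is increasing. It has three further properties.

(a) \emph{If $U \cap U'=\emptyset$, then $s(U) \cap s(U')=\emptyset$.} Indeed, \eqref{located} and Proposition \ref{facts}.(ii) give $s(U^c) \subset s(U)^c$.

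(b) \emph{If $U \neq \emptyset$, then $s(U) \neq \emptyset$.} Otherwise, $M_U$ would be amenable by \eqref{located}, whereas $G_U$ contains a copy of $\Gamma$.

(c) \emph{We have $s(U) \subset s(s(U))$.} Put $W=s(s(U))$. Inside $M \ovt M \ovt M$, we have
$$(\Delta \otimes \id)\Delta(M_U)=(\id \otimes \Delta)\Delta(M_U) \lessdot M \ovt \Delta(M_{s(U)}) \lessdot M \ovt M \ovt M_W .$$
By transitivity, the trace extends to a $(\Delta \otimes \id)\Delta(M_U)$-central state on $M \ovt M \ovt \langle M,M_W\rangle$. Restricting it to $\Delta(M) \ovt \langle M,M_W\rangle \cong M \ovt \langle M,M_W\rangle$, we get $\Delta(M_U) \lessdot M \ovt M_W$. This proves (c).

If $U \neq \emptyset$, then $s(U)$ meets $s(s(U))$ by (b) and (c), so $U$ meets $s(U)$ by (a). Now let $U$ be arbitrary and put $U_0=U \setminus s(U)$. Since $s(U_0) \subset s(U)$, the set $U_0$ does not meet $s(U_0)$, so it is empty. Thus $U \subset s(U)$, and \eqref{located} gives $\Delta(M_{U^c}) \prec M_{U^c} \ovt M_{U^c}$. It remains to replace $U$ by its complement.
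\end{proof}

Write $\widehat{M}=M \ovt M$ and $\widehat{M}_U=M_U \ovt M_U$, so that $\widehat{M}=\widehat{M}_U \ovt \widehat{M}_{U^c}$. The \emph{partial flip} $\sigma_U$ is the automorphism of $\widehat{M}$ which is the flip on $\widehat{M}_U$ and the identity on $\widehat{M}_{U^c}$.

\begin{thm} \label{flip}
For every clopen set $U \subset X$, there is a unitary $c_U \in \widehat{M}$ such that $\sigma_U \circ \Delta=\Ad(c_U) \circ \Delta$.
\end{thm}
\begin{proof}
We may assume that $U \neq \emptyset,X$. Put $P=\Delta(M_U)$ and $Q=\Delta(M_{U^c})$. The center of $P' \cap \widehat{M}$ commutes with $P$ and with $Q$, so it is trivial by Lemma \ref{large}. Moreover, $P \prec \widehat{M}_U$ by Proposition \ref{support}. In this situation, \cite[Proposition 12]{OP03} provides $t>0$ and a decomposition
$$\widehat{M}=N_1 \ovt N_2, \qquad N_1=(\widehat{M}_U)^t, \quad N_2=(\widehat{M}_{U^c})^{1/t},$$
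such that $P \subset N_1$ after a unitary conjugacy.

Put $Z=P' \cap N_1$. This is a factor and $Q \subset Z \ovt N_2$. By Proposition \ref{support}, we have $Q \prec N_2$ inside $\widehat{M}$. For $x \in Q$ and $a,b \in N_1$, the trace preserving expectations satisfy $E_{N_2}(axb)=E_{N_2}(xE_Z(ba))$. So Popa's criterion shows that $Q \prec N_2$ also holds inside $Z \ovt N_2$. Passing to relative commutants \cite[Lemma 3.5]{Va07}, we get
$$Z \prec Q' \cap (Z \ovt N_2)=\C.$$
Hence $Z$ is a matrix algebra. Moving it from $N_1$ to $N_2$, which only changes $t$, we may assume that $P \subset N_1$ and $Q \subset N_2$.

Let $\cK$ be the $M$-$\widehat{M}$-bimodule $\rL^2(\widehat{M})$, where $M$ acts through $\Delta$. We have just shown that $\cK \cong \cK_1 \otimes \cK_2$, where $\cK_1$ is an $M_U$-$\widehat{M}_U$-bimodule and $\cK_2$ is an $M_{U^c}$-$\widehat{M}_{U^c}$-bimodule. Both are irreducible because $\cK$ is. Let $\cK_i^\sigma$ be obtained from $\cK_i$ by composing the right action with the flip. Since $\sigma_X \circ \Delta=\Delta$, we have
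$$\cK_1^\sigma \otimes \cK_2^\sigma \cong \cK_1 \otimes \cK_2 .$$
As $M_U$-$\widehat{M}_U$-bimodules, the two sides are multiples of the irreducible bimodules $\cK_1^\sigma$ and $\cK_1$. Thus $\cK_1^\sigma \cong \cK_1$, and so $\cK_1^\sigma \otimes \cK_2 \cong \cK$. This means exactly that $\sigma_U \circ \Delta$ and $\Delta$ are unitarily conjugate.
\end{proof}

\section{Superrigidity of Boolean powers}

In this section, we prove Theorem \ref{main} and Corollary \ref{cor invariants}. We keep the notation of the previous section. The main point is the following consequence of Theorems \ref{gap} and \ref{flip}.

\begin{prop} \label{conjugate}
There is a unitary $w \in M \ovt M \ovt M$ such that $\pi_1=\Ad(w) \circ \pi_2$.
\end{prop}
\begin{proof}
Fix a metric on $X$. For each $n$, partition $X$ into nonempty clopen pieces of diameter at most $1/n$, and split every piece into two nonempty clopen halves. Let $U_n$ be the union of the first halves. Let $r_n : X \to U_n$ collapse every piece to a point of its first half, and let $r'_n : X \to U_n^c$ collapse every piece to a point of its second half. For every $g \in G$, we have $g \circ r_n=g \circ r'_n=g$ when $n$ is large enough. Therefore
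\begin{equation} \label{convergence}
\beta^i_{r_n} \circ \Delta \to \pi_i \quad \text{and} \quad \beta^i_{r'_n} \circ \Delta \to \pi_i
\end{equation}
pointwise in $\|\cdot\|_2$, for $i=1,2$.

Put $\alpha_n=\sigma_{U_n} \otimes \id$. Since $r_n$ takes its values in $U_n$ and $r'_n$ takes its values in $U_n^c$, we have
$$\alpha_n \circ \beta^1_{r_n}=\beta^2_{r_n} \circ \sigma_{U_n} \quad \text{and} \quad \alpha_n \circ \beta^1_{r'_n}=\beta^1_{r'_n} \circ \sigma_{U_n}.$$
With $a_n=\beta^2_{r_n}(c_{U_n})$ and $b_n=\beta^1_{r'_n}(c_{U_n})$, Theorem \ref{flip} then gives
\begin{align*}
\alpha_n \circ \beta^1_{r_n} \circ \Delta &= \Ad(a_n) \circ \beta^2_{r_n} \circ \Delta, \\
\alpha_n \circ \beta^1_{r'_n} \circ \Delta &= \Ad(b_n) \circ \beta^1_{r'_n} \circ \Delta.
\end{align*}
By \eqref{convergence}, the difference of the two left hand sides tends to $0$ pointwise in $\|\cdot\|_2$. Using \eqref{convergence} on the right hand sides, we see that the unitaries $w_n=b_n^*a_n$ satisfy
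$$\|w_n\pi_2(x)w_n^*-\pi_1(x)\|_2 \to 0 \quad \text{for all } x \in M.$$

It follows that $w_mw_n^*$ asymptotically commutes with $\pi_1(M)$ as $m,n \to \infty$. By Lemma \ref{large} and Theorem \ref{gap}, we get $|\tau(w_mw_n^*)| \to 1$. In other words, $(w_n)_n$ is a Cauchy sequence modulo $\T$. After passing to a subsequence and multiplying by scalars, it converges in $\|\cdot\|_2$ to the required unitary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given an isomorphism $\theta : L(\Lambda) \to L(G)$, we use it to identify the two algebras. By Theorem \ref{height}, it suffices to show that $\inf_h \mathrm{ht}(v_h)>0$.

Let $\Lambda$ act unitarily on $\ell^2(G^3)$ by $\rho(h)\xi=\pi_1(v_h)\xi\pi_2(v_h)^*$. Write $v_h=\sum_g f(g)u_g$ and take $a,b \in G^3$. By \eqref{pi}, we have
$$\langle \rho(h)u_a,u_b\rangle=\langle \pi_1(v_h)u_a,u_b\pi_2(v_h)\rangle=\sum f(g)f(g')\overline{f(k')f(k)},$$
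where the sum runs over all $(g,g',k,k') \in G^4$ such that
$$ga_1=b_1k', \qquad g'a_2=b_2k, \qquad ga_3=b_3k.$$
Each of the four variables determines the other three. H\"older's inequality thus gives
$$|\langle \rho(h)u_a,u_b\rangle| \leq \sum_{g \in G}|f(g)|^4 \leq \mathrm{ht}(v_h)^2 .$$
If $\mathrm{ht}(v_{h_n}) \to 0$ for some sequence $h_n \in \Lambda$, then $\rho(h_n) \to 0$ weakly. This is impossible, because the unitary $w$ of Proposition \ref{conjugate} is a nonzero $\rho$-invariant vector.
\end{proof}

For the last corollary, we need to know the direct factors of $G$.

\begin{lem} \label{direct}
Every direct factor of $G=\Gamma[X]$ is of the form $G_U$ for some clopen set $U \subset X$.
\end{lem}
\begin{proof}
Suppose that $G=H_1 \times H_2$. For every $z \in X$, the subgroups $H_1(z)$ and $H_2(z)$ of $\Gamma$ commute and generate $\Gamma$. If both were nontrivial, both would be amenable, and so would $\Gamma$. Hence the open sets $U_i=\{z \mid H_i(z) \neq \{e\}\}$ form a partition of $X$. Since $H_i \subset G_{U_i}$ for $i=1,2$, both inclusions are equalities.
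\end{proof}

\begin{proof}[Proof of Corollary \ref{cor invariants}]
$(\rm i)$ If the two factors are isomorphic, Theorem \ref{main} gives an isomorphism $\delta : \Gamma[X] \to \Gamma'[X]$. By Lemma \ref{direct}, $\delta$ induces an automorphism of the Boolean algebra of clopen sets, hence a homeomorphism $\phi$ of $X$. Since $K_z$ is the union of the $G_U$ with $z \notin U$, the map $\delta$ sends $K_z$ onto the kernel of the evaluation at $\phi(z)$. Passing to the quotients, we get $\Gamma \cong \Gamma'$. The converse is clear.

$(\rm ii)$ Suppose that $M^t \cong M$. Then some automorphism of $M \ovt M=M^t \ovt M^{1/t}$ maps $M \otimes 1$ onto $M^t \otimes 1$. Apply Theorem \ref{main} and Lemma \ref{direct} to $G \times G=\Gamma[X \sqcup X]$. They show that $M^t \otimes 1$ is unitarily conjugate to the algebra of maps supported in some clopen set $U \subset X \sqcup X$. Since $M^t \otimes 1$ and $M \otimes 1$ intertwine into each other, $U$ must be the first copy of $X$. So $M^t \otimes 1$ is unitarily conjugate to $M \otimes 1$. On the other hand, the $(M^t \otimes 1)$-$(M \otimes 1)$-bimodule $\rL^2(M \ovt M)$ is a multiple of an irreducible bimodule of right dimension $t$. We conclude that $t=1$.
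\end{proof}

\end{document}
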